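\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mthm}{Main Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Question}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\T{\mathbb{T}}
\def\co{\colon}
\DeclareMathOperator{\lk}{lk}

\title{Homotopy links in toroidal $3$-manifolds and the halting problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Milnor introduced link homotopy for links in an arbitrary $3$-manifold, and Habegger and Lin found an algorithm which decides it in the $3$-sphere. The purpose of this paper is to show that their algorithm has no counterpart in general. For every orientable $3$-manifold containing an incompressible torus, such as the $3$-torus or the exterior of a nontrivial knot, we prove that (1) link homotopy is undecidable, already for a fixed number of null-homotopic components, and (2) there is a link whose Milnor group has an unsolvable word problem and is not residually finite.
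\end{abstract}

\maketitle

\section{Introduction}

Recall from \cite{Milnor} that two links in a $3$-manifold are link homotopic if one can be deformed to the other while distinct components stay disjoint. Each component may pass through itself, so knotting is forgotten and only linking remains.

In $\R^3$ the resulting classification problem has been solved. Milnor \cite{Milnor} treated two and three components, and Levine \cite{Levine} treated four. Habegger and Lin \cite{HL} then described all homotopy links as orbits of homotopy string links, and deduced an algorithm for any number of components.

In other $3$-manifolds much less is known. There are equivariant linking numbers \cite{Schneiderman}, extensions of Milnor's $\overline\mu$-invariants \cite{Miller,Koschorke04,Stees}, and groups of homotopy string links over surfaces \cite{Yurasovskaya}. To our knowledge, however, it has remained open whether the classification of Habegger and Lin can be carried over to the generality in which Milnor defined the relation. In this paper we show that it cannot: in the presence of an incompressible torus, no algorithm decides link homotopy.

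Our starting point is the method by which Cohen, Komendarczyk, Koytcheff and Shonkwiler \cite{CKKS} showed that Koschorke's $\kappa$-invariant \cite{Koschorke97} separates homotopy string links. They use a group structure and the deletion of strands to confine the problem to the Borromean elements. These form an abelian group, which is detected by an invariant involving each strand exactly once. We study the same Borromean layer in a thickened torus. It is again abelian, and we find relations in it by deleting components. To detect its elements we use, in place of $\kappa$, a linear representation in which each component may act only once. The difference is that the layer is now infinitely generated, and its relations can imitate a computer.

Two further ideas are borrowed. The encoding of a counter machine by affine maps of the integers goes back to Minsky \cite{Minsky} and Conway \cite{Conway}. The simulation of such a machine by iterated commutators in a nilpotent-by-abelian group is due to Kharlampovich \cite{Kharlampovich}. In her setting the relations may be chosen freely. A link supplies only one relation for each component, and these relations are tied to one another by the symmetries of linking. Most of our work goes into realizing the relations we want while showing that the others do no harm.

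The sections are arranged as follows. Section~\ref{sec:milnor} recalls the Milnor group and states the main theorem. Section~\ref{sec:transition} reduces it to the case of a thickened torus. In Section~\ref{sec:algebra} we describe the Borromean layer and an undecidable linear problem. Section~\ref{sec:link} builds a link which imposes the relations of that problem, and Section~\ref{sec:rep} builds the representation. The main theorem is proved in Section~\ref{sec:proof}, and Section~\ref{sec:invariants} draws consequences for link-homotopy invariants.

\section{The Milnor group}\label{sec:milnor}

Throughout, $M$ is a connected orientable $3$-manifold, and links are ordered, oriented and tame. As the input of an algorithm, a link is given as a union of polygons in a fixed triangulation.

Let $L$ be a link in $M$. For each component $c$, form the normal closure of a meridian of $c$ in $\pi_1(M\setminus L)$. The \emph{Milnor group} $G_M(L)$ is the largest quotient of $\pi_1(M\setminus L)$ in which all of these subgroups become abelian. We write $N_c\subset G_M(L)$ for the abelian normal subgroup belonging to $c$. If $L'$ is a sublink, the kernel of $G_M(L)\to G_M(L')$ is the product of the $N_c$ over the deleted components.

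\begin{thm}[Milnor \cite{Milnor}]\label{thm:milnor}
Let $J$ be a knot in $M\setminus L$, and let $O$ be an unknot in a ball disjoint from $L$. Then $L\cup J$ is link homotopic to $L\cup O$ if and only if $J$ represents the identity of $G_M(L)$.
\end{thm}

\noindent Milnor works in an open manifold. Removing the boundary and one interior point from $M$ affects neither condition.

\begin{prob}\label{q:main}
Given $M$, is there an algorithm which decides whether two links in $M$ are link homotopic?
\end{prob}

\noindent For $M=S^3$ the answer is yes \cite{HL}. Call $M$ \emph{toroidal} if it contains an embedded torus whose fundamental group injects into $\pi_1M$. We allow this torus to be parallel to the boundary.

\begin{mthm}
There is an integer $n_0$ such that, for every toroidal $M$ and every $n\geq n_0$, no algorithm decides link homotopy of $n$-component links in $M$.

More precisely, there are a link $L\subset M$ with $n_0-1$ components and a computable family of knots $J_\nu\subset M\setminus L$, $\nu\in\Z$, such that:
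\begin{itemize}
\item[$(i)$] every component of $L\cup J_\nu$ is null-homotopic in $M$;
\item[$(ii)$] $L\cup J_\nu$ and $L\cup O$ become link homotopic when any one component is deleted;
\item[$(iii)$] the set of $\nu$ for which $L\cup J_\nu$ is link homotopic to $L\cup O$ is recursively enumerable but not recursive.
\end{itemize}
In particular, $G_M(L)$ has an unsolvable word problem.
\end{mthm}

\section{Transition between $M$ and the thickened torus}\label{sec:transition}

Let $V=\T^2\times[0,1]$, with its basepoint on the top boundary torus. Let $\pi=\langle t_1,t_2\rangle\cong\Z^2$ be the fundamental group of that torus. We regard $\pi$ as a subgroup of $\pi_1(V\setminus L)$ for every link $L$ in the interior of $V$, and we abbreviate $G_V(L)$ to $G(L)$. A toroidal $M$ contains a copy of $V$ in its interior for which $\pi\to\pi_1M$ is injective.

\begin{lem}\label{lem:embed}
For every link $L\subset V$, the homomorphism $G(L)\to G_M(L)$ is injective.
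\end{lem}

\begin{proof}
Let $\widehat M\to M$ be the covering with group $\pi$. Lift $V$ homeomorphically to $\widehat M$, and identify $V$ and $L$ with their lifts. The two boundary tori of $V$ split $\pi_1\widehat M$ as a graph of groups, in which the vertex group $\pi_1V$ is the whole group. Thus the graph is a tree, and each of the two other vertex groups equals its edge group. By van Kampen's theorem, $\pi_1(V\setminus L)\to\pi_1(\widehat M\setminus L)$ is an isomorphism.

Let $\widehat L$ be the full preimage of $L$, and let $\Gamma=\pi_1(\widehat M\setminus\widehat L)$, a subgroup of $\pi_1(M\setminus L)$. Filling in $\widehat L\setminus L$ gives a retraction $r\co\Gamma\to\pi_1(V\setminus L)$. For a component $c$, the normal closure of its meridian in $\pi_1(M\setminus L)$ lies in $\Gamma$ and is generated by meridians of the curves above $c$. Each of these is sent by $r$ to a meridian of $c$ or to $1$. So $r$ sends the defining relators of $G_M(L)$, and all their conjugates, to relators of $G(L)$. An element of $\pi_1(V\setminus L)$ which dies in $G_M(L)$ therefore dies in $G(L)$.
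\end{proof}

\section{Relevant algebraic structures}\label{sec:algebra}

\subsection{The Borromean layer}\label{sec:layer}
Let $L=L_0\cup K\subset V$, where $K$ is a distinguished component, and suppose that all components are null-homotopic in $V$. Write $N_K$ additively. Conjugation, $g\cdot h=ghg^{-1}$, makes it a module over $G(L)$. Since $N_K$ acts trivially on itself, it is also a module over
\[
\Gamma_0=\pi_1(V\setminus L_0).
\]
For a group element $y$, let $X(y)$ be the operator $y-1$. Thus $X(y)h$ is the group commutator of $y$ and $h$.

If $y\in N_c$, then $X(y)$ maps $N_K$ into the normal subgroup $N_K\cap N_c$, and it annihilates that subgroup. Hence
\begin{equation}\label{eq:once}
X(y)\,g\,X(y')=0\qquad\text{for all }y,y'\in N_c\text{ and }g\in G(L).
\end{equation}

Consider an operator $g_0X(y_1)g_1\cdots X(y_k)g_k$ with $y_i\in N_{c_i}$. We say that it \emph{involves} the components $c_1,\dots,c_k$. It is a \emph{complete product} if these are the components of $L_0$, each listed once. A complete product takes values in the intersection of all the $N_c$. The elements of this intersection die when any component is deleted, so they play the role of the Borromean string links of \cite{CKKS}.

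An identity between operators holds \emph{inside complete products} if it holds after any multiplication on the left and right which turns its terms into complete products.

A based meridian $m_c$ of $c$ determines, through its base path, a lift $\tilde c$ of $c$ to the universal cover $\R^2\times[0,1]$. The lifts of $c$ are the closed curves $g\tilde c$, $g\in\pi$.

\begin{lem}\label{lem:linking}
For distinct components $c,c'$ of $L_0$, the identity
\[
\sum_{g\in\pi}\lk(\tilde c,g\tilde c')\,\bigl[X(m_c),\,gX(m_{c'})g^{-1}\bigr]=0
\]
holds inside complete products. Here $[\,\cdot\,,\cdot\,]$ is the commutator of operators.
\end{lem}

\begin{proof}
By \eqref{eq:once}, a complete product is additive in each $y_i$. It is also unchanged when some $g_i$ is multiplied by an element of $\ker(G(L)\to\pi)$, because this kernel is generated by the normal subgroups attached to the components of $L$.

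A longitude $\lambda$ of $c$ commutes with $m_c$, so $[X(m_c),X(\lambda)]=0$. Write $\lambda$ as a product of conjugates of meridians and expand. Meridians of $K$ act trivially. Inside a complete product, \eqref{eq:once} removes every term involving a component other than $c'$, and every term involving $c'$ twice. What remains is the sum of the terms coming from meridians of $c'$. Meridians of the same lift $g\tilde c'$ contribute equally, and their total exponent in $\lambda$ is $\lk(\tilde c,g\tilde c')$.
\end{proof}

\begin{lem}\label{lem:delete}
Let $L'$ be a sublink of $L$ containing $K$, and suppose $h\in N_K$ dies in $G(L')$. Then $h$ is annihilated by every product which involves exactly the components of $L\setminus L'$, once each.
\end{lem}

\begin{proof}
Number the deleted components $c_1,\dots,c_k$ in the order in which they act. Then $h\in N_{c_1}\cdots N_{c_k}$. If $h'\in N_{c_i}\cdots N_{c_k}$ and $y\in N_{c_i}$, then $y$ commutes with $h'$ modulo $N_{c_{i+1}}\cdots N_{c_k}$. Hence $X(y)h'\in N_{c_{i+1}}\cdots N_{c_k}$. These subgroups are normal, so after $k$ steps we reach the trivial group.
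\end{proof}

\subsection{An undecidable equivalence relation}
A \emph{counter machine} has finitely many counters holding nonnegative integers, and states $0,\dots,q-1$. It halts in state $0$. Every other state $s$ carries one of two instructions. The first is to increment a given counter and go to $s'$. The second is to decrement a given counter and go to $s'$ if that counter is positive, and otherwise to go to $s''$. By a theorem of Minsky \cite[Chapter 14]{Minsky}, there is such a machine for which no algorithm decides, given a configuration, whether the machine eventually halts. Fix one.

Assign distinct primes $p_i$ to the counters. Encode state $s$ with counter values $a_i$ by the integer $q\prod p_i^{a_i}+s$. We now list finitely many \emph{rules}
\begin{equation}\label{eq:rule}
bn+j\ \sim\ b'n+j'\qquad(n\in\Z),
\end{equation}
with $b,b'>0$. Let $p$ be the prime of the counter addressed in state $s$.
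\begin{itemize}
\item An increment gives the rule $qn+s\sim qpn+s'$.
\item A decrement gives the rule $qpn+s\sim qn+s'$, and the rules $qpn+qr+s\sim qpn+qr+s''$ for $0<r<p$.
\item The last rule is $qn\sim qn+q$.
\end{itemize}
Let $\sim$ be the equivalence relation on $\Z$ generated by the rules.

\begin{lem}\label{lem:machine}
The set $\{\nu\in\Z\mid\nu\sim0\}$ is recursively enumerable but not recursive.
\end{lem}

\begin{proof}
Enumerability is clear. The left sides of all rules but the last partition $\Z\setminus q\Z$. Read from left to right, these rules define a map $f\co\Z\setminus q\Z\to\Z$ which performs one step of the machine on encoded configurations. Consider the property that $\nu$, or one of its iterates under $f$, lies in $q\Z$. It implies $\nu\sim0$. Conversely, it holds for $0$, and it holds for one side of a rule exactly when it holds for the other. So an encoded configuration is equivalent to $0$ if and only if the machine halts from it.
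\end{proof}

\subsection{A linear form of the problem}\label{sec:linear}
Define a finite index set $\Omega=\Omega_s\sqcup\Omega_h\sqcup\Omega_v$, whose elements we call \emph{steering}, \emph{horizontal} and \emph{vertical}. The set $\Omega_s$ consists of the coefficients $b,b'$ occurring in the rules, so it contains $q$. The set $\Omega_h$ is the set of rules, and $\Omega_v$ is a second copy of $\Omega_s$. Let
\[
F=\bigoplus_{b\in\Omega_s}\Z[\pi]\,e_b .
\]
Each index $\alpha$ has a \emph{direction} $\theta_\alpha\in\pi$, and each horizontal or vertical index has an element $u_\alpha\in F$:
\begin{align*}
&b\in\Omega_s: &\theta_b&=t_1t_2^{-b};\\
&\alpha\in\Omega_h\text{ the rule \eqref{eq:rule}}: &\theta_\alpha&=t_1, &u_\alpha&=(t_2-1)(t_2^{j}e_b-t_2^{j'}e_{b'});\\
&\alpha\in\Omega_v\text{ the copy of }b: &\theta_\alpha&=t_2, &u_\alpha&=(t_1-1)(e_b-e_q).
\end{align*}
Let $R\subset F$ be the additive subgroup generated by the elements
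\begin{equation}\label{eq:R}
\begin{aligned}
&g(\theta_b-1)e_b &&(b\in\Omega_s,\ g\in\pi),\\
&\theta_\alpha^n(\theta_\alpha-1)u_\alpha &&(\alpha\in\Omega_h\cup\Omega_v,\ n\in\Z).
\end{aligned}
\end{equation}
It is important that $R$ is not required to be a submodule. Put
\[
\varphi=(t_1-1)(t_2-1),\qquad w_\nu=\varphi\,(t_2^\nu-1)e_q .
\]

\begin{lem}\label{lem:linear}
If $\nu\sim0$, then $w_\nu\in R$. Otherwise $w_\nu\notin R\otimes\Q$.
\end{lem}

\begin{proof}
Let $\overline F$ be the quotient of $F$ by the first family in \eqref{eq:R}. It has a $\Z$-basis $[b,n]=t_2^ne_b$, on which $t_1[b,n]=[b,n+b]$. The image of $R$ is $\varphi R_0$, where $R_0$ is spanned by the elements
\[
[b,bn+j]-[b',b'n+j']\quad\text{for each rule},\qquad [b,n]-[q,n]\quad\text{for each }b .
\]
Thus $\overline F/R_0$ is the free abelian group on $\Z/{\sim}$. The image of $w_\nu$ in $\overline F$ is $\varphi([q,\nu]-[q,0])$. On the summand indexed by $b$, the element $\varphi$ acts as multiplication by the nonzero Laurent polynomial $(t_2^b-1)(t_2-1)$. So it is injective on $\overline F\otimes\Q$, and the lemma follows.
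\end{proof}

\section{A link which imposes the relations}\label{sec:link}

\subsection{A system of Bing doubles}\label{sec:bing}
Recall that the untwisted Bing double $B$ in $U=S^1\times D^2$ has the following properties.
\begin{itemize}
\item Each of its two components bounds a disk in $U$.
\item In the universal cover of $U$ it lifts to an infinite chain. Each lift has linking numbers $+1$ and $-1$ with its two neighbors, and $0$ with all other lifts.
\item The standard embedding $U\subset S^3$ makes $B$ an unlink. Hence $\pi_1(U\setminus B)$ maps to a free group $\langle y,y'\rangle$. Meridians of the two components go to conjugates of $y$ and $y'$, and the longitude $S^1\times\{\mathrm{pt}\}\subset\partial U$ goes to $1$.
\end{itemize}

Choose disjoint layers $\T^2\times I_\alpha\subset V$, one for each $\alpha\in\Omega$. In the layer of $\alpha$, take a thin solid torus $U_\alpha$ around a straight curve of class $\theta_\alpha$, framed by the layer. Place a Bing double $B_\alpha$ in it. We may assume that the vertical segment through the basepoint misses every $U_\alpha$.

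Base meridians $m_\alpha,m'_\alpha$ of the two components of $B_\alpha$ as follows. Descend vertically to the layer, move straight to $U_\alpha$, and continue inside $U_\alpha$ so that the two resulting lifts are neighbors. When $c$ is one of these components we also write $m_c$ for its meridian.

Next, for every component $c$ of a horizontal $B_\alpha$ and every component $c'$ of a vertical $B_\beta$, push a finger of $c'$ along an arc and clasp $c$. Take the arcs disjoint from each other, from the rest of the link, and from the base paths. Choose each one in the homotopy class which joins the lift $\tilde c'$ to the lift $\tilde c$. Call the resulting link $L_0$. Then
\begin{equation}\label{eq:clasp}
\lk(\tilde c,\tilde c')=\pm1,\qquad \lk(\tilde c,g\tilde c')=0\quad(g\neq1).
\end{equation}
If we delete all horizontal doubles, or all vertical doubles, the remaining link and its base paths can be isotoped back to the layered position.

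\subsection{The last component}
Define
\[
d_\alpha=m_\alpha m'_\alpha m_\alpha^{-1}m_\alpha'^{-1},\qquad D_\alpha=d_\alpha-1\in\Z[\Gamma_0].
\]
Order each of $\Omega_s,\Omega_h,\Omega_v$, and write all products over these sets in decreasing order. For $b\in\Omega_s$ put
\[
\mu_b=\prod_{b'\in\Omega_s\setminus\{b\}}t_2D_{b'}t_2^{-1}.
\]
Define an additive map
\[
E\co F\to\Z[\Gamma_0],\qquad E(ge_b)=g\,D_b\,\mu_b\quad(g\in\pi).
\]
For a horizontal or vertical index $\alpha$, let $\beta<\alpha$ range over the smaller indices of the same kind, and put
\[
\mu_\alpha=\Bigl(\prod_{\beta<\alpha}D_\beta\Bigr)E(u_\alpha).
\]
Finally, for every $\alpha\in\Omega$ set
\[
\ell_\alpha=(\theta_\alpha-1)\mu_\alpha .
\]

The \emph{window} of $\alpha$ is the set $W_\alpha$ of indices $\beta$ for which $D_\beta$ occurs in $\mu_\alpha$. Thus $W_b=\Omega_s\setminus\{b\}$, and otherwise $W_\alpha=\Omega_s\cup\{\beta<\alpha\}$. Note that $\alpha\notin W_\alpha$, and that $W_\alpha\cup\{\alpha\}$ never contains both a horizontal and a vertical index.

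Expand $\mu_\alpha=\sum_g n_{\alpha,g}\,g$, where each $g$ is a word in $t_1,t_2$ and the $d_\beta$ with $\beta\in W_\alpha$. For a component $c$ of $B_\alpha$ define
\begin{equation}\label{eq:gamma}
k_c=m_c^{-1}\theta_\alpha^{-1}m_c\theta_\alpha,\qquad
\gamma_c=\prod_g(g^{-1}k_c\,g)^{n_{\alpha,g}},\qquad
\gamma=\prod_{c\subset L_0}\gamma_c ,
\end{equation}
with the products taken in any fixed order. Let $K$ be a knot in the interior of $V\setminus L_0$ which, together with a base path, represents $\gamma$. Let $x$ be its meridian, based along the same path. Our link is
\[
L=L_0\cup K .
\]
All its components are null-homotopic in $V$, so Section~\ref{sec:layer} applies. By \eqref{eq:once}, $D_\alpha$ acts on $N_K$ as $[X(m_\alpha),X(m'_\alpha)]$.

Put $P=\prod_{\alpha\in\Omega_h}D_\alpha$ and $Q=\prod_{\alpha\in\Omega_v}D_\alpha$, and define a homomorphism
\[
T\co F\to N_K,\qquad T(w)=QP\,E(w)\,x .
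\]
The operator $QPE(w)$ is a linear combination of complete products, so $T$ takes values in the Borromean layer.

\subsection{Relations in the Borromean layer}

\begin{lem}\label{lem:commute}
The following identities hold inside complete products.
\begin{itemize}
\item[$(i)$] $\theta_\alpha D_\alpha=D_\alpha\theta_\alpha$ for every $\alpha$.
\item[$(ii)$] $D_\alpha D_\beta=D_\beta D_\alpha$ for $\alpha$ horizontal and $\beta$ vertical.
\end{itemize}
\end{lem}

\begin{proof}
Let $c,c'$ be the components of $B_\alpha$, and abbreviate $X(m_c)$ and $X(m_{c'})$ to $X$ and $X'$. The neighbors of $\tilde c$ are $\tilde c'$ and $\theta\tilde c'$, where $\theta=\theta_\alpha^{\pm1}$. Lemma~\ref{lem:linking}, applied to $(c,c')$ and to $(c',c)$, gives
\[
[X,X']=[X,\theta X'\theta^{-1}],\qquad [X,X']=[\theta^{-1}X\theta,X'] .
\]
Conjugating the second identity by $\theta$ and comparing it with the first proves $(i)$.

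For $(ii)$, Lemma~\ref{lem:linking} and \eqref{eq:clasp} show that each of $X(m_\alpha),X(m'_\alpha)$ commutes with each of $X(m_\beta),X(m'_\beta)$ inside complete products.
\end{proof}

\begin{lem}\label{lem:test}
Let $c$ be a component of $B_\alpha$, and let $L'=K\cup c\cup\bigcup_{\beta\in W_\alpha}B_\beta$. Then $X(m_c)\,\ell_\alpha\,x$ dies in $G(L')$.
\end{lem}

\begin{proof}
We work in $G(L')$, and we may assume that $L'\setminus K$ is in layered position. Then $c$ bounds a disk $\Delta\subset U_\alpha$. This disk misses the doubles $B_\beta$ with $\beta\in W_\alpha$, their based meridians, and the loops $t_1,t_2$. Since the other component of $B_\alpha$ has been deleted, $m_c$ is represented by a loop crossing $\Delta$ once.

Make $K$ transverse to $\Delta$. The longitude $\lambda=\partial\Delta$ is a product of meridians of $K$, one for each intersection point. For such a point, let $p$ be the loop which follows $K$ up to the point and returns through $\Delta$ and along the base path of $c$. The corresponding meridian is $p^{-1}xp$. So in additive notation
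\[
\lambda=\Bigl(\sum\pm\,p^{-1}\Bigr)x .
\]
The sum in parentheses is an equivariant intersection number with $\Delta$. It depends only on the class of $\gamma$ in $\pi_1(V\setminus(L'\setminus K))$, so we may compute it from the word \eqref{eq:gamma}. We will multiply by $X(m_c)$ afterwards. By \eqref{eq:once} we may therefore set $m_c=1$ in each $p$.

In this fundamental group, $d_\alpha$ and the meridians of the deleted components are trivial. Hence $\gamma=a\gamma_ca'$, where $a$ and $a'$ are words without the letter $m_c$, lying in the normal closure of the meridians of the window. A factor
\[
g^{-1}k_cg=g^{-1}m_c^{-1}\theta_\alpha^{-1}m_c\theta_\alpha g
\]
of $\gamma_c$ crosses $\Delta$ twice, with opposite signs, at $p=ag^{-1}$ and at $p=ag^{-1}\theta_\alpha^{-1}$. Up to a global sign it contributes $(\theta_\alpha-1)ga^{-1}$. Its inverse contributes the negative of this. Summing over the factors,
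\[
X(m_c)\lambda=\pm X(m_c)\,\ell_\alpha\,a^{-1}x .
\]
The left side is zero, because $\lambda$ commutes with $m_c$. Finally, $\ell_\alpha$ is a combination of products involving every component of the window. So $\ell_\alpha a^{-1}x=\ell_\alpha x$ by \eqref{eq:once}.
\end{proof}

\begin{prop}\label{prop:upper}
$T(R)=0$.
\end{prop}

\begin{proof}
Apply Lemmas~\ref{lem:test} and~\ref{lem:delete} to each of the two components of $B_\alpha$. They give
\begin{equation}\label{eq:key}
Z\,D_\alpha\,\ell_\alpha\,x=0
\end{equation}
whenever $Z$ is a product involving, once each, the components of the $B_\beta$ with $\beta\notin W_\alpha\cup\{\alpha\}$. We now go through the generators \eqref{eq:R}.

For $b\in\Omega_s$, Lemma~\ref{lem:commute}$(i)$ and \eqref{eq:key} give
\[
T\bigl(g(\theta_b-1)e_b\bigr)=QP\,g(\theta_b-1)D_b\mu_b\,x=QP\,g\,D_b\ell_b\,x=0 .
\]
Let $\alpha$ be horizontal. Inside complete products $t_1$ commutes with every factor of $P$, by Lemma~\ref{lem:commute}$(i)$. Hence
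\[
T\bigl(t_1^n(t_1-1)u_\alpha\bigr)=Q\Bigl(\prod_{\beta>\alpha}D_\beta\Bigr)t_1^n\,D_\alpha\ell_\alpha\,x=0 .
\]
For vertical $\alpha$, first replace $QP$ by $PQ$ using Lemma~\ref{lem:commute}$(ii)$. Then argue in the same way with $t_2$.
\end{proof}

\section{A multilinear representation}\label{sec:rep}

We now show that, rationally, $T$ kills nothing outside $R$. The representation is constructed for each Bing double separately, and then extended over $K$.

\subsection{The representation on $L_0$}
Let $\deg_\alpha\co\pi\to\Z$ be a surjection with kernel $\langle\theta_\alpha\rangle$. For $b\in\Omega_s$ normalize it by $\deg_bt_2=1$.

Let $A_\alpha$ be the quotient of the free product $\Q[z^{\pm1}]*\Q\langle X,X'\rangle$ by all monomials in which $X$ occurs twice or $X'$ occurs twice. The remaining monomials form a basis. Send the free group $\langle y,y'\rangle$ to the units of $A_\alpha$ by $y\mapsto1+X$ and $y'\mapsto1+X'$.

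The complement of the interior of $U_\alpha$ in $V$ is the product of a circle and a pair of pants. Its fundamental group is $\langle\theta_\alpha\rangle\times\langle\tau,\delta\rangle$. Here $\langle\tau,\delta\rangle$ is free, $\tau\in\pi$ has $\deg_\alpha\tau=1$, and $\delta$ is the meridian of $U_\alpha$. So the homomorphism $\pi_1(U_\alpha\setminus B_\alpha)\to\langle y,y'\rangle$ of Section~\ref{sec:bing} extends, by $\tau\mapsto z$, to a homomorphism
\[
\rho_\alpha\co\pi_1(V\setminus B_\alpha)\to A_\alpha^\times .
\]
It sends $g\in\pi$ to $z^{\deg_\alpha g}$. It sends $m_\alpha,m'_\alpha$ to conjugates of $1+X,1+X'$ by elements of $\langle y,y'\rangle$.

Let $A=\bigotimes_{\alpha\in\Omega}A_\alpha$, and write $X_\alpha,X'_\alpha$ for the generators of the factor $\alpha$. Forgetting all doubles but one in each factor, we obtain
\[
\rho=\bigotimes_\alpha\rho_\alpha\co\Z[\Gamma_0]\to A .
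\]
For $c\subset B_\alpha$, the element $\rho(m_c)$ lies in the factor $\alpha$, where $\theta_\alpha$ is trivial. Consequently
\begin{equation}\label{eq:rho}
\rho(k_c)=1,\qquad\rho(\gamma)=1 .
\end{equation}
Since monomials with a repeated letter vanish, we also have $\rho(D_\alpha)=[X_\alpha,X'_\alpha]$.

Let $\mathcal I\subset A$ be the left ideal generated by all $X_\alpha\rho(\ell_\alpha)$ and $X'_\alpha\rho(\ell_\alpha)$. Let $H=A/\mathcal I$, a left $\Gamma_0$-module, and let $\xi\in H$ be the class of $1$. For $c\subset B_\alpha$, the element $\rho(m_c)-1$ is a combination of nonempty words in $X_\alpha,X'_\alpha$. Thus
\begin{equation}\label{eq:fixed}
(m_c-1)\,\ell_\alpha\,\xi=0 .
\end{equation}

\subsection{Extension over $K$}

\begin{lem}\label{lem:extend}
There is a homomorphism $\hat\rho\co\pi_1(V\setminus L)\to H\rtimes\rho(\Gamma_0)$ lifting $\rho$, such that $\hat\rho(x)=(\xi,1)$, and $\hat\rho(m_c)$ is conjugate to $(0,\rho(m_c))$ for every $c\subset L_0$.
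\end{lem}

\begin{proof}
Let $Y$ be the compact exterior of $L_0$ in $V$, with local coefficients $H$. Let $\partial_+\subset\partial Y$ consist of one meridional annulus on the boundary torus of each component of $L_0$. Let $\partial_-$ be the closure of the rest of $\partial Y$. Then $\partial_-$ contains $\partial V$, and also a meridian of each component.

Consider the exact sequence
\[
H^1(Y\setminus K,\partial_+;H)\longrightarrow H^2(Y,Y\setminus K;H)\longrightarrow H^2(Y,\partial_+;H).
\]
Since $\gamma$ acts trivially, the Thom isomorphism identifies the middle group with $H$, and the first map with evaluation on $x$. Poincar\'e--Lefschetz duality identifies the last group with $H_1(Y,\partial_-;H)$. Up to sign, the second map sends $\xi$ to the class of $K$ with coefficient $\xi$.

Suppose this class vanishes. Then there is a crossed homomorphism $f\co\pi_1(V\setminus L)\to H$ with $f(x)=\xi$ which is principal on each $\langle m_c\rangle$, and $\hat\rho=(f,\rho)$ is as required. So it suffices to show that the class of $K$ in $H_1(Y;H)$ comes from $\partial_-$.

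Let $\mathfrak a$ be the augmentation ideal of $\Z[\Gamma_0]$. Then $H_1(Y;H)$ is the kernel of $\mathfrak a\otimes_{\Gamma_0}H\to H$, and our class is $(\gamma-1)\otimes\xi$. For $g\in\Gamma_0$, $k\in\ker\rho$ and $h\in H$, we have
\[
(gk-1)\otimes h=(g-1)\otimes h+(k-1)\otimes h .
\]
It follows that $(k-1)\otimes h$ is additive in $k\in\ker\rho$, and that $g(k-1)\otimes h=(k-1)\otimes h$. In particular,
\[
(g^{-1}kg-1)\otimes h=(k-1)\otimes gh .
\]
For $c\subset B_\alpha$ we have $\theta_\alpha m_c(k_c-1)=m_c\theta_\alpha-\theta_\alpha m_c$, and therefore
\[
(k_c-1)\otimes h=(m_c-1)\otimes(\theta_\alpha-1)h-(\theta_\alpha-1)\otimes(m_c-1)h .
\]
Substituting \eqref{eq:gamma} and using \eqref{eq:rho}, we find
\[
(\gamma-1)\otimes\xi=\sum_\alpha\sum_{c\subset B_\alpha}(m_c-1)\otimes\ell_\alpha\xi\ -\ \sum_\alpha\sum_{c\subset B_\alpha}(\theta_\alpha-1)\otimes(m_c-1)\mu_\alpha\xi .
\]
By \eqref{eq:fixed}, each term of the first sum is a cycle carried by a meridian. The second sum is then a cycle as well. It is carried by the top boundary torus, since all $\theta_\alpha$ lie in $\pi$. Both sums therefore come from $\partial_-$.
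\end{proof}

\begin{lem}\label{lem:factor}
The homomorphism $\hat\rho$ factors through $G(L)$.
\end{lem}

\begin{proof}
The normal closure of $x$ maps into the abelian group $H$. For the other components, let $H\rtimes\rho(\Gamma_0)$ act on $\widehat H=H\oplus\Q$ by
\[
(h,a)\cdot(h',s)=(ah'+sh,\ s).
\]
This action is faithful on $H$. Its kernel consists of the pairs $(0,a)$ with $a$ acting trivially on $H$. We record below why this causes no loss.

Let $c\subset L_0$, and let $X_c$ be the generator $X_\alpha$ or $X'_\alpha$ belonging to $c$. Let $A_c\subset A$ be the two-sided ideal generated by $X_c$, so that $A_c^2=0$. Let $H_c=A_c\xi$, a submodule of $H$ annihilated by $A_c$. Consider the set of pairs $(h,a)\in H\rtimes\rho(\Gamma_0)$ with $h\in H_c$ and $a\in1+A_c$. In terms of $\widehat H$, such pairs move every vector by an element of $H_c$ and fix $H_c$. They form a subgroup, and it is abelian in the semidirect product itself, because
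\[
(h,a)(h',a')=(h+h',\ a+a'-1).
\]
It is normal: conjugation by $\rho(\Gamma_0)$ preserves $H_c$ and $1+A_c$, and conjugation by $h'\in H$ changes $h$ by $(1-a)h'\in H_c$. This abelian normal subgroup contains $(0,\rho(m_c))$. By Lemma~\ref{lem:extend} it contains the image of the normal closure of $m_c$.
\end{proof}

\subsection{Reading off the Borromean layer}
The tensor products of monomials form a basis of $A$. Call a basis element \emph{admissible} if each of its factors has the form $z^{i_\alpha}XX'z^{j_\alpha}$, and the following conditions hold:
\begin{itemize}
\item[(a)] there is $g\in\pi$ with $i_\alpha+j_\alpha=\deg_\alpha g$ for all $\alpha\in\Omega$;
\item[(b)] $i_\alpha=0$ for all horizontal and vertical $\alpha$;
\item[(c)] there is $b\in\Omega_s$ with $j_b=0$ and $j_{b'}=-1$ for all other $b'\in\Omega_s$.
\end{itemize}
The index $b$ is unique. So is $g$, because both horizontal and vertical indices exist. Define a linear map $\Phi\co A\to F\otimes\Q$ by sending an admissible basis element to $ge_b$, and every other basis element to $0$.

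The element $\rho(QP\,E(ge_b))$ is a pure tensor. Its factors are
\begin{align*}
&[X,X']\,z^{\deg_\alpha g} &&\text{for }\alpha\in\Omega_h\cup\Omega_v,\\
&z^{\deg_b g}\,[X,X'] &&\text{for the index }b,\\
&z^{\deg_{b'}g+1}\,[X,X']\,z^{-1} &&\text{for }b'\in\Omega_s\setminus\{b\}.
\end{align*}
Exactly one basis element in its expansion is admissible. Therefore
\begin{equation}\label{eq:read}
\Phi\bigl(\rho(QP\,E(w))\bigr)=w\qquad(w\in F).
\end{equation}

\begin{lem}\label{lem:Phi}
$\Phi(\mathcal I)\subset R\otimes\Q$.
\end{lem}

\begin{proof}
The ideal $\mathcal I$ is spanned by the elements $a\,S\,\rho(\ell_\alpha)$, where $a=\bigotimes a_\beta$ is a basis element and $S\in\{X_\alpha,X'_\alpha\}$.

Suppose first that $\alpha=b\in\Omega_s$. Compare the expansions of $aS\rho(\theta_b\mu_b)$ and $aS\rho(\mu_b)$.
\begin{itemize}
\item In the factor $b$ they agree, and they end in $S$ with no power of $z$ after it.
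\item In any other steering factor $b'$, they vanish unless $a_{b'}$ is a power of $z$. They then end in $z^{-1}$, and they differ by $z^{\deg_{b'}\theta_b}$ on the left.
\item In a horizontal or vertical factor $\beta$, they differ by $z^{\deg_\beta\theta_b}$ on the right.
\end{itemize}
So corresponding basis elements in the two expansions are admissible simultaneously. When they are, both have index $b$ in (c), and their elements $g$ in (a) differ by $\theta_b$. Hence $\Phi(aS\rho(\ell_b))$ is either $0$ or of the form $g(\theta_b-1)e_b$.

Now let $\alpha$ be horizontal; the vertical case is the same with $t_2$ in place of $t_1$. Since $t_1$ is trivial in every horizontal factor,
\[
\rho(\ell_\alpha)=\Bigl(\prod_{\beta<\alpha}[X_\beta,X'_\beta]\Bigr)\,\rho\bigl(E((t_1-1)u_\alpha)\bigr).
\]
Consider the element $aS\prod_{\beta<\alpha}[X_\beta,X'_\beta]\,\rho(E(ge_b))$. Its expansion contains an admissible basis element precisely when there is $g'\in\pi$ such that
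\begin{itemize}
\item $a_\beta=z^{\deg_\beta g'}$ for $\beta\in\Omega_s$;
\item $a_\beta=1$ for $\beta<\alpha$, $a_\alpha S=XX'$, and $\deg_\alpha g'=0$;
\item $a_\beta=XX'z^{\deg_\beta g'}$ for all remaining $\beta$.
\end{itemize}
These conditions do not depend on $g$ or $b$. When they hold, $g'$ is a power of $t_1$, and $\Phi$ takes the value $g'ge_b$. Thus $\Phi(aS\rho(\ell_\alpha))$ is either $0$ or of the form $t_1^n(t_1-1)u_\alpha$.
\end{proof}

\begin{prop}\label{prop:lower}
If $T(w)=0$, then $w\in R\otimes\Q$.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:extend} and~\ref{lem:factor}, $\hat\rho$ restricts to a map of $\Gamma_0$-modules $N_K\to H$ sending $x$ to $\xi$. If $T(w)=0$, then $\rho(QP\,E(w))\in\mathcal I$. Now apply \eqref{eq:read} and Lemma~\ref{lem:Phi}.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

Let $n_0=2|\Omega|+2$, and place the link $L$ of Section~\ref{sec:link} in $V\subset M$. From $\nu$ we can compute a word in $t_1,t_2,x$ and the $m_c$ which represents $T(w_\nu)$. From this word we can compute a polygonal knot $J_\nu\subset V\setminus L$ representing it.

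The element $T(w_\nu)$ lies in $N_c$ for every component $c$ of $L$. Hence $J_\nu$ is null-homotopic in $V$, as are the components of $L$, which proves $(i)$. For the same reason, $J_\nu$ is trivial in the Milnor group of every proper sublink of $L$. By Theorem~\ref{thm:milnor}, this proves $(ii)$; the deletion of $J_\nu$ itself needs no argument.

By Theorem~\ref{thm:milnor} and Lemma~\ref{lem:embed}, $L\cup J_\nu$ is link homotopic to $L\cup O$ in $M$ if and only if $T(w_\nu)=0$ in $G(L)$. If $\nu\sim0$, then $T(w_\nu)=0$ by Lemma~\ref{lem:linear} and Proposition~\ref{prop:upper}. If $\nu\not\sim0$, then $T(w_\nu)\neq0$ by Lemma~\ref{lem:linear} and Proposition~\ref{prop:lower}. Lemma~\ref{lem:machine} now gives $(iii)$, and with it the unsolvability of the word problem.

For $n>n_0$, add to both links a trivial link of $n-n_0$ components in a small ball. This does not change whether they are link homotopic. Indeed, the new components can be deleted from any link homotopy. Conversely, a piecewise linear link homotopy sweeps out a $2$-dimensional set, so it misses some small ball, into which the new components can first be moved.\hfill$\Box$

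\section{Consequences for link-homotopy invariants}\label{sec:invariants}

Call a sequence of link-homotopy invariants \emph{effective} if there is an algorithm which, given $i$ and two links, decides whether the $i$th invariant agrees on them.

\begin{cor}
Let $M$ be toroidal.
\begin{itemize}
\item[$(i)$] For $n\geq n_0$, no effective sequence of invariants separates $n$-component homotopy links in $M$.
\item[$(ii)$] The Milnor group $G_M(L)$ is not residually finite.
\end{itemize}
\end{cor}

\begin{proof}
A separating sequence would let us enumerate the integers $\nu\not\sim0$. Together with the enumeration of the integers $\nu\sim0$, this contradicts Lemma~\ref{lem:machine}.

For $(ii)$, we can list the homomorphisms from the finitely presented group $\pi_1(V\setminus L)$ onto finite groups, and check which of them factor through $G(L)$. If $G(L)$ were residually finite, this would enumerate the $\nu$ with $T(w_\nu)\neq0$, giving the same contradiction. By Lemma~\ref{lem:embed}, $G_M(L)$ contains $G(L)$.
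\end{proof}

\begin{rem}
Some hypothesis on $M$ is needed. The kernel of $G_M(L)\to\pi_1M$ is a product of finitely many abelian normal subgroups, so it is nilpotent. If $M$ is compact and $\pi_1M$ is finite, every Milnor group in $M$ is therefore finitely generated and virtually nilpotent. Such groups are residually finite and have solvable word problem.

Our argument uses the torus in Lemma~\ref{lem:commute}: a horizontal and a vertical Bing double commute at one crossing, and each can slide along its own direction. It does not settle Question~\ref{q:main} for the solid torus or for closed hyperbolic manifolds. We have also made no attempt to minimize $n_0$.
\end{rem}

\end{document}
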